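\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Gc}{\mathcal G}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Xc}{\mathcal X}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Sc}{\mathcal S}
\newcommand{\scal}[1]{\langle #1\rangle}
\newcommand{\la}{\lessapprox}
\newcommand{\ga}{\gtrapprox}

\title[Failure of scattering for NLS with potential]{Failure of small data scattering for the cubic Schr\"odinger equation with a positive short-range potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
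\subjclass[2020]{35Q55; 35B40; 35P25}
\keywords{Nonlinear Schr\"odinger equation; Short-range potential; Scattering; Weakly localized solution; Inverse cascade}

\begin{document}

\begin{abstract}
We study the equation
\[
i\partial_t u+\Delta u-Vu=\pm|u|^2u,\quad (t,x)\in\R\times\R^3,
\]
when the potential is not repulsive. We construct a smooth, radial, positive potential, which is a symbol of order $-\mu$ for every $\mu<2$, such that both the defocusing and the focusing equation have arbitrarily small solutions that do not scatter. All solutions of the linear equation scatter. The nonlinear solutions tend to zero uniformly, but an arbitrarily large fraction of their mass stays in the region $|x|\le t^{1/3}$. The decay of the potential is optimal in the scale of powers, since small solutions scatter when $\mu>2$.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}
This paper concerns the Cauchy problem
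\begin{equation}\label{NLS}
\left\{\begin{array}{rcl}
i\partial_t u+\Delta u-Vu&=&\iota|u|^2u,\quad (t,x)\in\R\times\R^3,\\
u(0,x)&=&u_0(x),
\end{array}\right.
\end{equation}
with $\iota=1$ (defocusing) or $\iota=-1$ (focusing). The potential is smooth, non-negative and of short range: for some $\mu>1$ and all multi-indices $\nu$,
\begin{equation}\label{condV}
V\ge0,\qquad |\partial^\nu V(x)|\le C_\nu\scal{x}^{-\mu-|\nu|}.
\end{equation}
Under \eqref{condV}, the operator $\Hc:=-\Delta+V$ has purely absolutely continuous spectrum and its wave operators are complete \cite[Theorems XIII.33 and XIII.58]{RS}. Thus for every $f\in L^2$ there is $f_+\in L^2$ such that
\begin{equation}\label{linscat}
\lim_{t\to\infty}\|e^{-it\Hc}f-e^{it\Delta}f_+\|_{L^2}=0.
\end{equation}
The problem \eqref{NLS} is locally well-posed in $H^1$ and conserves
\begin{align*}
M(u)&:=\int|u|^2dx,\tag{Mass}\\
E(u)&:=\frac12\int\big(|\nabla u|^2+V|u|^2\big)dx+\frac\iota4\int|u|^4dx.\tag{Energy}
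\end{align*}
Hence solutions are global if $\iota=1$ or if $u_0$ is small in $H^1$. We ask whether they inherit the behavior of the linear flow.

\begin{definition}[Scattering]
A forward global solution of \eqref{NLS} scatters in $H^s$ if $\|u(t)-e^{-it\Hc}u_+\|_{H^s}\to0$ as $t\to\infty$ for some $u_+\in H^s$.
\end{definition}

\subsection{Known results}
When $\mu>2$, the potential lies in $L^{3/2}$ and in the Kato class. Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$, and let $E_0$ be the focusing energy with $V=0$. The following is a special case of the results of Hong.

\begin{theorem}[\cite{Hong}]\label{Hong}
Assume \eqref{condV} with $\mu>2$. Then all solutions with sufficiently small $H^1$ data scatter in $H^1$. If moreover $x\cdot\nabla V\le0$, then all defocusing $H^1$ solutions scatter in $H^1$, and so do the focusing solutions with
\[
E(u_0)M(u_0)<E_0(Q)M(Q),\qquad \|\Hc^{1/2}u_0\|_{L^2}\|u_0\|_{L^2}<\|\nabla Q\|_{L^2}\|Q\|_{L^2}.
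\]
\end{theorem}

For radial repulsive potentials, Hamano--Ikeda \cite{HI} treated all intercritical powers with radial data. Dinh \cite{Dinh} removed the symmetry of the data, and derived scattering from a bound on the potential energy along the flow. In \cite[Section 7]{Dinh} the argument is also applied to $V=c|x|^{-\mu}$ with $c>0$ and $0<\mu<2$. For such slowly decaying potentials the basic linear estimates are due to Mizutani. In the smooth case they read as follows.

\begin{theorem}[\cite{Miz}]
Let $0<\mu<2$ and let $V$ satisfy the bounds \eqref{condV}. Assume that $V\gtrsim\scal{x}^{-\mu}$ on $\R^3$ and $-x\cdot\nabla V\gtrsim\scal{x}^{-\mu}$ for large $|x|$. Then $e^{-it\Hc}$ satisfies all global Strichartz estimates.
\end{theorem}

Apart from the small data part of Theorem \ref{Hong}, all these results assume that $V$ is repulsive, whereas \eqref{linscat} does not. Hong \cite{Hong} and Forcella--Visciglia \cite{FV} asked whether such an assumption is really needed for nonlinear scattering. Global Strichartz estimates can fail for slowly decaying potentials \cite{GVV}, but this does not by itself produce a non-scattering solution.

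A related question comes from the soliton resolution problem. General decomposition theorems \cite{Tao,LS,SS} write a solution as a free wave plus a \emph{weakly localized} part, which may spread sublinearly; see also \cite{HJW}. Examples in which this part does spread were given by Yafaev \cite{Yaf} and Soffer--Wu \cite{SW}. They rely on an attractive potential well which expands with time.

\subsection{Main result}
We show that such solutions exist for an autonomous defocusing equation with a positive potential.

\begin{theorem}[Failure of scattering]\label{main}
There is a radial potential $V\in C^\infty(\R^3)$, $V>0$, which satisfies \eqref{condV} for every $\mu<2$ and has the following property. For each sign $\iota$ and each $\delta\in(0,1)$, \eqref{NLS} has a non-zero radial solution $u\in C([0,\infty),H^2)$ such that
\begin{equation}\label{main1}
\sup_{t\ge0}\|u(t)\|_{H^2}\le\delta,\qquad \lim_{t\to\infty}\|u(t)\|_{L^\infty}=0,
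\end{equation}
and
\begin{equation}\label{main2}
\liminf_{t\to\infty}\int_{t^{1/3-\delta}\le|x|\le t^{1/3}}|u(t,x)|^2dx\ge(1-\delta)M(u_0).
\end{equation}
In particular $u$ does not scatter, even in $L^2$: for every $u_+\in L^2$,
\begin{equation}\label{main3}
\liminf_{t\to\infty}\|u(t)-e^{-it\Hc}u_+\|_{L^2}^2\ge(1-\delta)M(u_0).
\end{equation}
\end{theorem}

Together with Theorem \ref{Hong}, this identifies the critical rate of decay.

\begin{corollary}
Let $\mu>1$, $\mu\ne2$, and $\iota=\pm1$. Small $H^1$ data scatter for every potential satisfying \eqref{condV} if and only if $\mu>2$.
\end{corollary}

\begin{remark}
By \eqref{main1} and \eqref{main3}, $u$ is not asymptotic to a sum of solitary waves and a free wave. We know of no earlier weakly localized solution of an autonomous defocusing equation with a non-negative potential.
\end{remark}

\begin{remark}
For $\iota=-1$ and small $\delta$, the solution lies far below the ground state threshold, and $\|u(t)\|_{L^4}\to0$. So neither the threshold theorem nor the scattering criterion of \cite{Dinh} extends to all potentials satisfying \eqref{condV}. Our potential has the form $(1+o(1))V_0$ at infinity, where $V_0=|x|^{-2+o(1)}$ is repulsive.
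\end{remark}

\begin{remark}
The potential belongs to $L^q$ for all $q>\frac32$, but it is not a Kato potential. We do not settle Hong's question for large data within the Kato class, nor the endpoint $\mu=2$.
\end{remark}

\subsection{Outline of the proof}
We build an infinite cascade towards zero frequency.

First, we add to $V_0$ weak oscillating terms, which we call gratings. A pair of Bragg mirrors traps one prescribed frequency in a shell $|x|\approx L$ for a long time, and is transparent to the other frequencies. This device goes back to von Neumann--Wigner \cite{vNW}. Locking the phase of the potential to a Pr\"ufer angle is familiar from the theory of embedded eigenvalues; see \cite{Nab,Sim,KLS,JL}.

Second, the nonlinearity converts a trapped mode $a$ into two modes $b,c$ with frequencies $\lambda_b\ll\lambda_a$ and $\lambda_c\simeq2\lambda_a$. The cold mode $b$ is trapped much farther out. The hot mode $c$ is split again. After $n^2$ splittings, almost all the energy is carried by a fraction $2^{-n^2}$ of the mass, and only this fraction is released. These losses are summable in $n$. Each splitting follows a heteroclinic orbit, as in the cascade to high frequencies of \cite{CKSTT}; see \cite{Chen} for infinite cascades on the torus. One more grating makes the coupling non-zero, in the spirit of quasi-phase matching in optics \cite{ABDP}. A splitting takes time $L^{3+o(1)}$, which explains the exponent $\frac13$.

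Third, we correct the approximate cascade to an exact solution without a shadowing argument. Suppose that a mirror reduces amplitudes by a factor $A$. The outgoing resolvent then amplifies errors by about $A^2$. We use another right inverse, which admits a little incoming radiation and amplifies only by about $A$. We shall have $A\le L^{0.51}$, while the nonlinearity has relative size $L^{-1+o(1)}$, so a contraction argument applies. It is carried out at fixed radius in the frequency variable dual to time, as in local smoothing theory \cite{KPV}.

Section \ref{S2} fixes the notation. The potential is constructed in Section \ref{S3}, and the linear estimates are proved in Section \ref{S4}. Section \ref{S5} contains the approximate cascade, and Section \ref{S6} the proof of Theorem \ref{main}.

\section{Preliminaries}\label{S2}

\subsection{Radial reduction and Pr\"ufer variables}
Put $r=|x|$, $w=ru$ and $H:=-\partial_r^2+V$. Then \eqref{NLS} becomes
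\begin{equation}\label{eqw}
(H-i\partial_t)w+\iota r^{-2}|w|^2w=0,\qquad w(t,0)=0.
\end{equation}
Norms of functions of $r$ are taken on $(0,\infty)$ with respect to $dr$.

Let $D(r):=\exp((\log r)^{7/8})$. Fix a smooth, positive, radial, non-increasing function $V_0$ on $\R^3$, and $R_0>1$, such that
\begin{equation}\label{V0}
V_0=c_0r^{-2}D(r)^4\ \text{ and }\ -(rV_0)'\ge\tfrac12V_0\ \text{ for }r\ge R_0,\qquad r^2V_0\le\tfrac18\ \text{ for }r\le R_0.
\end{equation}
The last condition is obtained by multiplying $V_0$ by a small constant. The potential will be $V=V_0+W$, where $|W|\le\frac12V_0$ and $W=0$ on $[0,R_0]$.

For $0<\tau\le\tau_0$ define $\rho=\rho(\tau)$ by $V_0(\rho)=\tau/4$, and put $B:=\tau\rho^2$. We fix $\tau_0<1$ so small that
\begin{equation}\label{rho}
\rho\ge4R_0,\qquad V_0(\rho/4)\ge2\tau,\qquad 1\le B^{3/2}\le\tau^{-0.01},\qquad \sup_{r\le\rho}r^2V_0\le B.
\end{equation}
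On $[\rho,\infty)$ the function $p:=\sqrt{\tau-V_0}$ satisfies $p\sim\sqrt\tau$, $p^2\ge3V_0$, $|p'|\lesssim p/r$ and $\int|p'|/p\,dr\le1$. We write a non-zero real solution of $Hy=\tau y$ as
\[
y=Rp^{-1/2}\sin\theta,\qquad y'=Rp^{1/2}\cos\theta,\qquad R>0.
\]
Then
\begin{equation}\label{prufer}
\theta'=p-\frac Wp\sin^2\theta+\frac{p'}{2p}\sin2\theta,\qquad
(\log R)'=\frac W{2p}\sin2\theta-\frac{p'}{2p}\cos2\theta.
\end{equation}
For any complex function $y$ we put $R[y]:=(p|y|^2+|y'|^2/p)^{1/2}$. A solution is \emph{regular} if $y(0)=0$ and $y'(0)>0$.

\subsection{Scales}
For integers $n\ge n_*$ set
\[
L_n:=e^{n^4},\qquad D_n:=D(L_n)=e^{n^{7/2}},\qquad K_n:=D_n^3/L_n,\qquad Z_n:=[L_n/2,\,n^2L_n].
\]
We write $L,D,K$ when $n$ is understood. The notation $X\la Y$ means $X\le e^{Cn^3}Y$, and $X\approx Y$ means $X\la Y\la X$. The symbols $\lesssim$ and $\sim$ involve constants independent of $n$, and $o(1)$ refers to $n\to\infty$. All of these are uniform in $n_*$ and in the parameters introduced below, and $n_*$ is taken sufficiently large. Note that
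\[
e^{Cn^3}=D^{o(1)},\qquad D=L^{o(1)},\qquad V_0\approx D^4L^{-2}\ \text{ on }Z_n.
\]
For fixed $j$ we have $L_{n+j}\approx L_n$, $D_{n+j}\approx D_n$ and $K_{n+j}=e^{-(4j+o(1))n^3}K_n$.

\begin{lemma}[Averaging]\label{avg}
Let $J\subset Z_n$ be an interval. Let $\Phi,\Delta\in C^1(J)$ be real, with
\[
|\Delta|\ga K,\qquad|\Delta'|\la K/L,\qquad|\Phi'-\Delta|\la D/L.
\]
Then, for $f\in C^1(J)$,
\[
\Big|\int_Jfe^{i\Phi}dr\Big|\la D^{-2}L\,\sup_J\big(|f|+L|f'|\big).
\]
\end{lemma}

\begin{proof}
Write $e^{i\Phi}=(i\Delta)^{-1}(e^{i\Phi})'-\Delta^{-1}(\Phi'-\Delta)e^{i\Phi}$. Integrate the first term by parts and estimate the second directly. Since $D/K=D^{-2}L$, the bound follows.
\end{proof}

\section{Construction of the potential}\label{S3}

\subsection{Modes and frequencies}
A \emph{chain of stage $n$} is a list of $n^2+1$ labels, called \emph{modes} of stage $n$. The first is its \emph{head} and the last is its \emph{leaf}. Each mode $a$ which is not a leaf has two children. The hot child $c$ is the next mode in the same chain. The cold child $b$ is the head of a new chain of stage $n+1$. We call $a\to(b,c)$ a \emph{split} of stage $n$, and reserve the letters $a,b,c$ for this situation.

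For each $n\ge n_*$ we also start two chains without a parent, one for each sign $\iota$. Their heads are the \emph{roots}. This defines a forest. The number of its modes of stage at most $n$ is $e^{O(n\log n)}$.

Each split of stage $n$ carries two parameters
\begin{equation}\label{param}
x_a\in[0,\tfrac12],\qquad d_a\in[-L_n^{-5/2},L_n^{-5/2}].
\end{equation}
They stay free until Lemma \ref{tune}. Each mode $v$ receives a frequency $\lambda_v=k_v^2$, with $k_v>0$, and a radius $r_v$. For a head of stage $n$ we take $r_v=L_n$ and some $\lambda_v\in[K_n^2,2K_n^2]$ independent of the parameters. Along the chain we put
\begin{equation}\label{freq}
\lambda_c=2\lambda_a-\lambda_b+d_a,\qquad r_c=r_a+x_aL_n.
\end{equation}
Thus $K_n^2\le\lambda_v\le2^{n^2+1}K_n^2$ at stage $n$.

We say that $(v_1,v_2,v_3)$ \emph{resonates with} $v$ if the multisets $\{v_1,v_3\}$ and $\{v_2,v\}$ are equal, or if they are $\{a,a\}$ and $\{b,c\}$, in either order, for some split.

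\begin{lemma}[Separation]\label{sep}
The frequencies of the heads can be chosen so that the following holds for all parameters. In each statement, $n$ is the least stage of a mode which occurs with non-zero total coefficient.
\begin{itemize}
\item[(i)] If $j_v$ are integers with $0<\sum|j_v|\le6$, then $|\sum j_vk_v|\ge K_{n+20}$.
\item[(ii)] If $(v_1,v_2,v_3)$ does not resonate with $v$, then $|\lambda_{v_1}-\lambda_{v_2}+\lambda_{v_3}-\lambda_v|\ge K_{n+20}^2$.
\end{itemize}
\end{lemma}

\begin{proof}
At stage $n$ the parameters change $\lambda_v$ by at most $L^{-2.4}$, and $k_v$ by at most $L^{-1.4}$. So it suffices to prove the bounds with $K_{n+19}$ when all $d_a$ vanish.

We assign frequencies stage by stage, first to the roots and then split by split along each chain. At a split of stage $n$, the free variable $\lambda_b$ ranges over an interval of length $K_{n+1}^2$. Consider the vectors $(j_v)$ with $\sum|j_v|\le6$ and $(j_b,j_c)\ne(0,0)$ which involve only $b$, $c$ and modes already treated. There are $e^{O(n\log n)}$ of them. We have
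\[
\frac d{d\lambda_b}\sum j_vk_v=\frac{j_b}{2k_b}-\frac{j_c}{2k_c},\qquad\frac d{d\lambda_b}\sum j_v\lambda_v=j_b-j_c.
\]
Since $k_b=o(k_c)$, the first derivative has a fixed sign and modulus at least $e^{-n^2}/K_n$. Also $e^{Cn^2}K_nK_{n+3}=o(K_{n+1}^2)$. We can therefore choose $\lambda_b$ so that, for all these vectors,
\begin{equation}\label{sep1}
\Big|\sum j_vk_v\Big|\ge K_{n+3},\qquad\text{and}\qquad\Big|\sum j_v\lambda_v\Big|\ge K_{n+3}^2\ \text{ if }j_b\ne j_c.
\end{equation}
A root is treated like $b$, with $j_c=0$.

In (i) at most six modes occur. Hence there is $n'\in[n,n+15]$ such that none of them has stage in $(n',n'+3]$. By \eqref{sep1}, the modes of stage at most $n'$ contribute at least $K_{n'+3}$ in modulus. The others contribute $o(K_{n'+3})$. This proves (i).

In (ii), if two siblings $b,c$ have equal non-zero coefficients, they form the whole positive part or the whole negative part of the sum. We then replace $\lambda_b+\lambda_c$ by $2\lambda_a$. After at most two replacements no such pair is left. The resulting vector is non-zero, because we are not in the resonant case, and its least stage is still $n$. The gap used for (i) does not separate siblings, so the same argument applies with the second bound in \eqref{sep1}.
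\end{proof}

\subsection{Gratings}
Fix a non-negative function in $C_c^\infty(0,1)$ with integral one. For an interval $J$, let $\sigma_J$ be its affine rescaling which is supported in $J$ and has integral one. For a mode $v$ of stage $n$, put
\[
I_v:=[r_v,r_v+L],\qquad I_v^+:=[r_v-\tfrac Ln,\,r_v+L+\tfrac Ln]\subset Z_n,\qquad
A_v:=\begin{cases}L^{1/2}D^{10}&\text{if $v$ is a leaf},\\ L^{0.51}&\text{otherwise}.\end{cases}
\]
Let $\theta_v$ be the Pr\"ufer angle of the regular solution with $\tau=\lambda_v$. We define
\begin{equation}\label{W}
W:=\sum_gW_g,\qquad W_g:=2\omega_g\beta_g(r)\sin\Theta_g(r).
\end{equation}
The \emph{gratings} $g$ of stage $n$ are of two kinds.
\begin{itemize}
\item The \emph{trap} of a mode $v$ of stage $n$ has $\omega_g=2k_v$, $\Theta_g=2\theta_v$ and
\[
\beta_g=\beta_v:=\log(D^{10})\,\sigma_{[r_v-L/n,\,r_v]}-\log(A_v)\,\sigma_{[r_v+L,\,r_v+L+L/n]}.
\]
\item The \emph{coupler} of a split of stage $n$ has $\omega_g=k_c-k_b$, $\Theta_g=\theta_c-\theta_b+\frac\pi2$ and $\beta_g=\sigma_{[r_a+L/2,\,r_a+L]}$. It is supported in $I_a\cap I_c$.
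\end{itemize}

The angles depend on $W$, so \eqref{W} is to be read as an induction on $n$. We put $W=0$ outside the intervals $Z_n$. Suppose $W$ is known to the left of $Z_n$. Only modes of stages $n$ and $n+1$ enter \eqref{W} on $Z_n$. For these modes $\rho(\lambda_v)<L_n/2$, and their angles at $L_n/2$ are known. Inserting \eqref{W} into the first equation of \eqref{prufer} gives a finite, smooth, globally Lipschitz system for these angles on $Z_n$. Its solution defines $W$ on $Z_n$. By uniqueness, it consists of the Pr\"ufer angles of the resulting potential. On each bounded interval, $W$ depends continuously on finitely many parameters.

\begin{lemma}\label{propV}
We have $|W|\le\frac12V_0$ and $W/V_0\to0$ at infinity, and $V=V_0+W$ satisfies \eqref{condV} for every $\mu<2$. On $Z_n$, for the modes of stages $n,n+1$ and the gratings of stage $n$,
\begin{equation}\label{Wbd}
|W|\la D^3L^{-2},\qquad|\theta_v'-k_v|+|\Theta_g'-\omega_g|\la D/L.
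\end{equation}
Moreover, $\Gamma:=-\sum_g2\omega_g^{-1}\beta_g\sin\Theta_g$ satisfies on $Z_n$
\begin{equation}\label{Gamma}
|\Gamma|\la D^{-3},\qquad|\Gamma'|\la L^{-1},\qquad|W-\Gamma''|\la DL^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
We have $\omega_g\approx K$ and $|\beta_g^{(j)}|\la L^{-1-j}$. This gives the bound on $W$, and hence $|W|/V_0\la D^{-1}$. The second bound in \eqref{Wbd} follows from \eqref{prufer} and $|p-k_v|\le V_0/k_v$.

Differentiating \eqref{prufer} gives $|\theta_v''|\la D^3L^{-2}$ and, by induction, $|\theta_v^{(j)}|\la K^j$ for each $j\ge1$. Thus $|W^{(j)}|\la D^3L^{-2}K^j=L^{-2-j+o(1)}$, which proves \eqref{condV}. Finally, \eqref{Gamma} follows by differentiating $\Gamma$ twice. The largest error is $\beta_g(\Theta_g'^2-\omega_g^2)/\omega_g$, whose modulus is $\la DL^{-2}$.
\end{proof}

\section{Linear theory}\label{S4}

\subsection{The oscillatory region}
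We say that a grating $g$ of stage $n$ \emph{reflects} $\tau>0$ if $|2\sqrt\tau-\omega_g|<K_{n+50}$. By Lemma \ref{sep}(i), at most one grating reflects a given $\tau$. Put $A(\tau):=\exp\|\beta_g\|_{L^1}$ if $g$ reflects $\tau$, and $A(\tau):=1$ for all other real $\tau$. In the first case,
\begin{equation}\label{Atau}
\tau=L^{-2+o(1)},\qquad A(\tau)\le L^{0.51}D^{10}\le\tau^{-0.26}.
\end{equation}

\begin{lemma}[Transfer estimate]\label{transfer}
Let $0<\tau\le\tau_0$, $Hy=\tau y$ and $\rho(\tau)\le s\le r$. Then
\[
R[y](r)\lesssim R[y](s)\exp\int_s^r|\beta_g|,
\]
where $g$ is the grating that reflects $\tau$. The exponential is omitted if there is none.

If $y$ is the regular solution with $\tau=\lambda_v$, then $\log R(r)-\log R(s)=\int_s^r\beta_v+O(1)$. The error is $o(1)$ if $r,s\in Z_n$ and $v$ has stage $n$.
\end{lemma}

\begin{proof}
We may assume that $y$ is real and non-zero. In \eqref{prufer}, the term containing $p'$ contributes $O(1)$. A grating of stage $n$ contributes the integral of
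\begin{equation}\label{contr}
\frac{W_g}{2p}\sin2\theta=\frac{\omega_g\beta_g}{2p}\big[\cos(\Theta_g-2\theta)-\cos(\Theta_g+2\theta)\big].
\end{equation}
On $Z_n\cap[\rho,\infty)$ we have $p\ga D^2/L$. Hence $|\theta'-p|\la D/L$, and $f:=\omega_g\beta_g/(2p)$ satisfies $|f|+L|f'|\la D/L$.

We apply Lemma \ref{avg} with $\Delta=\omega_g\pm2p$. Since $|p-\sqrt\tau|\le\sqrt{V_0}\la K/D$, the condition $|\Delta|\ga K$ holds unless the sign is negative and $g$ reflects $\tau$. All the other terms of stage $n$ therefore contribute $\la D^{-1}$ in total, and this is summable in $n$.

If $g$ reflects $\tau$, then $\omega_g/(2p)=1+O(e^{-n^3})$ on $Z_n$, and $\|\beta_g\|_{L^1}\lesssim n^4$. So the remaining term contributes at most $\int_s^r|\beta_g|+o(1)$. For the regular solution with $\tau=\lambda_v$, the reflecting grating is the trap of $v$, and $\Theta_g-2\theta=0$. The contribution is then $\int_s^r\beta_v+o(1)$. In this case we also have $\int_{Z_n}|p'|/p=o(1)$.
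\end{proof}

\subsection{A right inverse at fixed frequency}
We next treat the interval $[0,\rho]$, which contains the turning point.

\begin{lemma}[Interior estimate]\label{inner}
Let $0<\tau\le\tau_0$. The regular solution satisfies
\begin{equation}\label{inner1}
|y(r)|\lesssim r\,\tau^{1/4}R[y](\rho),\qquad0\le r\le\rho.
\end{equation}
The Green function $G^0$ of $H-\tau$ on $[0,\rho]$, with boundary conditions $y(0)=0$ and $y'(\rho)=i\sqrt\tau\,y(\rho)$, satisfies
\begin{equation}\label{inner2}
|G^0(r,s)|\lesssim B\min\{r,s\}.
\end{equation}
\end{lemma}

\begin{proof}
The Green function exists because the regular solution is real, and it is symmetric in $r,s$. Let $y$ be either the regular solution or $G^0(\cdot,s)$. Put
\[
\eta:=e^{-\Gamma}y,\qquad q:=e^\Gamma(y'-\Gamma'y),\qquad P:=|q|^2+(\tau-V_0)|\eta|^2.
\]
Wherever $Hy=\tau y$, we have $\eta'=e^{-2\Gamma}q$ and $q'=e^{2\Gamma}(V_0-\tau+W-\Gamma''-\Gamma'^2)\eta$. Therefore
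\[
(rP)'=|q|^2+\big(\tau-(rV_0)'\big)|\eta|^2+2r\,\mathrm{Re}(\eta\bar q)\big[2(V_0-\tau)\sinh2\Gamma+e^{2\Gamma}(W-\Gamma''-\Gamma'^2)\big].
\]
On $[0,\rho]$ we have $\tau\le4V_0$. By \eqref{Gamma}, the last term has modulus $\la D^{-1}\sqrt{V_0}|\eta||q|$ on $Z_n$, and it vanishes outside these intervals. We absorb it using \eqref{V0}. On $[0,R_0]$ we use \eqref{V0} and Hardy's inequality. Writing $\|q\|$ for the norm in $L^2(0,\rho)$, and $(rP)'$ for the pointwise derivative, we obtain
\begin{equation}\label{mor}
\tfrac12\|q\|^2\le\int_0^\rho(rP)'dr,\qquad|y(r)|\lesssim r^{1/2}\|q\|.
\end{equation}
Also $P(\rho)\lesssim|y'(\rho)|^2+\tau|y(\rho)|^2$, because $|\Gamma'|\le\sqrt{V_0}$.

For the regular solution, this gives $|y(r)|\lesssim(r\rho)^{1/2}\tau^{1/4}R[y](\rho)$. By \eqref{rho}, $V\ge\tau$ on $[0,\rho/4]$. So the regular solution is positive and convex there, and $y(r)/r$ increases. This proves \eqref{inner1}.

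For $y=G^0(\cdot,s)$, the derivative jumps by $-1$ at $s$. The quantity $\mathrm{Im}(\bar yy')$ is constant on each side of $s$, so $\sqrt\tau|y(\rho)|^2\le|y(s)|$. Hence $\rho P(\rho)\lesssim B^{1/2}s^{1/2}\|q\|$. The jump of $rP$ at $s$ is $O(s+s|q(s-)|)$. Averaging $q$ over $[s/2,s]$ and using $|q'|\lesssim V_0|\eta|$, we get $|q(s-)|\lesssim Bs^{-1/2}\|q\|$. So \eqref{mor} yields $\|q\|^2\lesssim s+Bs^{1/2}\|q\|$, and
\[
|G^0(r,s)|\lesssim B(rs)^{1/2}.
\]
Let $r\le s$ and $r':=\min\{s,\rho/4\}\ge s/4$. If $r\ge r'$, this is \eqref{inner2}. If $r<r'$, convexity gives $|G^0(r,s)|\le(r/r')|G^0(r',s)|\lesssim Br$.
\end{proof}

We now define a kernel $G_\tau(r,s)$ for each real $\tau\ne0$. By the \emph{Volterra kernel} we mean the solution of $(H-\tau)y=\delta_s$ which vanishes for $r\le s$.
\begin{itemize}
\item For $\tau<0$, we take the kernel of the Dirichlet resolvent $(H-\tau)^{-1}$.
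\item For $\tau>\tau_0$, we take the Volterra kernel.
\item For $0<\tau\le\tau_0$, we take the Volterra kernel if $s\ge\rho$. If $s<\rho$, we take $G^0(\cdot,s)$ and continue it to $r>\rho$ as a solution of $Hy=\tau y$.
\end{itemize}
The kernel is jointly measurable. For $F\in L^1$, the function $y=G_\tau F:=\int G_\tau(\cdot,s)F(s)ds$ solves $(H-\tau)y=F$ with $y(0)=0$. No radiation condition is imposed at infinity.

\begin{proposition}\label{green}
We have
\begin{align}
|G_\tau(r,s)|&\lesssim A(\tau)|\tau|^{-0.01}\min\{r,s,|\tau|^{-1/2}\},&&0<|\tau|\le\tau_0,\label{G1}\\
|G_\tau(r,s)|&\lesssim(1+|\tau|^{-0.29})\min\{r,1\}\scal{s}^{0.96},&&\tau\ne0.\label{G2}
\end{align}
\end{proposition}

\begin{proof}
Let $\tau<0$. Since $V\ge0$, the kernel is positive and dominated by the free one. The latter is at most $\min\{r,s,|\tau|^{-1/2}\}$. For $\tau>\tau_0$, Gronwall's inequality and $\int V\,dr<\infty$ give $|G_\tau|\lesssim\min\{r,1\}$.

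Let $0<\tau\le\tau_0$. If $s<\rho$, Lemmas \ref{inner} and \ref{transfer} give $|G_\tau|\lesssim A(\tau)B\min\{r,s\}$, and we have $s\le B^{1/2}\tau^{-1/2}$. If $s\ge\rho$, Lemma \ref{transfer} gives $|G_\tau|\lesssim A(\tau)\tau^{-1/2}$, and $r\ge s\ge\tau^{-1/2}$ on the support. With \eqref{rho}, this proves \eqref{G1}. The bound \eqref{G2} follows from \eqref{Atau} and $\min\{s,|\tau|^{-1/2}\}\le s^{0.96}|\tau|^{-0.02}$.
\end{proof}

\subsection{Trapped modes}
Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $v$ of stage $n$, let $\varphi_v$ be the regular solution with $\tau=\lambda_v$, normalized so that
\[
\phi_v(r):=\chi\big(r/(n^2L)\big)\varphi_v(r)\quad\text{satisfies}\quad\|\phi_v\|_{L^2}=1.
\]
Let $p_v$ be the corresponding function $p$. Put $R_v:=R[\varphi_v]$ and $\gamma_v:=R_v(n^2L)^2$. The number $\gamma_v$ measures the rate at which the mode leaks out of its trap.

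\begin{lemma}\label{modes}
For $r\ge\rho(\lambda_v)$,
\begin{equation}\label{Rv}
R_v(r)\sim(k_v/L)^{1/2}\exp\int_{r_v}^r\beta_v.
\end{equation}
In particular, $\gamma_v\approx L^{-3}D^{-17}$ if $v$ is a leaf, and $\gamma_v=L^{-3.02+o(1)}$ otherwise. Moreover,
\begin{equation}\label{shape}
\begin{gathered}
\phi_v=(1+o(1))\sqrt{2/L}\,\sin\theta_v\ \text{ on }I_v,\qquad|\phi_v|\lesssim L^{-1/2}\ \text{ on }I_v^+,\\
|\phi_v|\la rL^{-3/2}D^{-7}\ \text{ outside }I_v^+.
\end{gathered}
\end{equation}
The function $(H-\lambda_v)\phi_v$ is supported in $[n^2L,2n^2L]$, and its $L^1$ norm is $O((k_v\gamma_v)^{1/2})$.
\end{lemma}

\begin{proof}
Put $R_*:=R_v(r_v)$. Lemma \ref{transfer} gives \eqref{Rv} with $R_*$ in place of $(k_v/L)^{1/2}$. It also gives $R_v=(1+o(1))R_*$ on $I_v$.

To the left of $I_v^+$ we have $|\varphi_v|\lesssim rk_v^{1/2}D^{-10}R_*$. This follows from \eqref{inner1} if $r\le\rho$, and from $rk_v\ge1$ if $r\ge\rho$. To the right of $I_v^+$ we have $|\varphi_v|\lesssim k_v^{-1/2}R_*/A_v$. On $I_v$, Lemma \ref{avg} shows that $\sin^2\theta_v$ has mean $\frac12+o(1)$. The normalization therefore gives $R_*^2=(2+o(1))k_v/L$, and \eqref{Rv} and \eqref{shape} follow. For the last assertion, use $|\varphi_v'|+k_v|\varphi_v|\lesssim(k_v\gamma_v)^{1/2}$ for $r\ge n^2L$, and $k_vL\ge1$.
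\end{proof}

We shall often use the consequences
\begin{equation}\label{sup}
\|\phi_v\|_{L^\infty}\lesssim L^{-1/2},\qquad\|\phi_v/r\|_{L^\infty}\lesssim L^{-3/2},\qquad\|\phi_v\|_{L^1}\la L^{1/2}.
\end{equation}
The next lemma says that, near $\lambda_v$, only the component of the source along $\phi_v$ is fully amplified.

\begin{lemma}[Response near a trapped frequency]\label{resp}
Let $v$ have stage $n$, let $|\tau-\lambda_v|\le L^{-2.9}$, and let $y=G_\tau F$ with $F\in L^1$. Then
\begin{align}
|y(r)|&\le L^{1.54}\min\{r,1\}\|F\|_{L^1},&&r>0,\label{resp1}\\
|y(r)|&\lesssim(k_v\gamma_v)^{-1/2}\Big|\int F\phi_v\,dr\Big|+L^{1.3}\|F\|_{L^1},&&r\ge n^2L.\label{resp2}
\end{align}
\end{lemma}

\begin{proof}
The first bound follows from \eqref{G1} and \eqref{Atau}. For the second, assume $\|F\|_{L^1}=1$, and put $r_1:=r_v+L$ and $r_2:=n^2L$. On $[0,r_2]$ we have $(H-\lambda_v)y=\tilde F:=F+(\tau-\lambda_v)y$. By \eqref{resp1}, $\|\tilde F-F\|_{L^1(0,r_2)}\le L^{-0.35}$.

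We use the Pr\"ufer variables of frequency $\lambda_v$. Let $\tilde\varphi$ be the solution with amplitude $1/R_v(r_1)$ and angle $\theta_v(r_1)+\frac\pi2$ at $r_1$. Its Wronskian with $\varphi_v$ has modulus one. By Lemma \ref{transfer} and \eqref{Rv}, $R[\tilde\varphi]\lesssim\gamma_v^{-1/2}$ on $[r_1,r_2]$. Write
\[
(y,y')=\alpha\,(\varphi_v,\varphi_v')+\tilde\alpha\,(\tilde\varphi,\tilde\varphi').
\]
Then $\tilde\alpha(0)=0$ and, up to fixed signs, $\tilde\alpha'=\tilde F\varphi_v$ and $\alpha'=\tilde F\tilde\varphi$. Since $|\phi_v|\lesssim L^{-1}$ beyond $r_2$, we get
\[
|\tilde\alpha(r_2)|\le\Big|\int F\phi_v\,dr\Big|+CL^{-0.85},\qquad
|\alpha(r_2)|\lesssim\frac{R[y](r_1)}{R_v(r_1)}+(k_v\gamma_v)^{-1/2}.
\]
Taylor's formula on an interval of length $1/k_v$ gives $|y'(r_1)|\lesssim k_v\|y\|_{L^\infty}+1$. Hence $R[y](r_1)\lesssim k_v^{1/2}L^{1.54}$. It follows that
\[
k_v^{-1/2}R[y](r_2)\lesssim(k_v\gamma_v)^{-1/2}\Big(\Big|\int F\phi_v\,dr\Big|+L^{-0.85}\Big)+A_v^{-1}L^{1.54}+k_v^{-1}.
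\]
As $(k_v\gamma_v)^{-1/2}\le L^{2.02}$, this is bounded by the right side of \eqref{resp2}. The only grating that reflects $\tau$ is the trap of $v$, which lies to the left of $r_2$. So Lemma \ref{transfer} and variation of constants propagate the bound to $r\ge r_2$, with an additional term $O(1/k_v)$.
\end{proof}

\subsection{The time-dependent problem}
We write $h(t)=\int e^{-it\tau}\hat h(\tau)d\tau$ and $|h|_q:=\|\scal{\tau}^4\hat h\|_{L^q(\R)}$. For functions of $(t,r)$ define
\begin{align*}
\|h\|_\Xc&:=\sup_{r>0}\frac{|h(\cdot,r)|_1+|h(\cdot,r)|_{10/7}}{\min\{r,1\}},\\
\|F\|_\Yc&:=\int_0^\infty\scal{s}^{0.96}\big(|F(\cdot,s)|_1+|F(\cdot,s)|_{5/2}\big)ds,\\
\|h\|_\Sc&:=\sum_{j=0}^2\sup_{t\in\R}\|\partial_t^jh(t)\|_{L^2}.
\end{align*}
The operator $\Gc$ given by $\widehat{\Gc F}(\tau,\cdot):=G_\tau\hat F(\tau,\cdot)$ is a right inverse of $H-i\partial_t$.

\begin{lemma}[Mass estimate]\label{mass}
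Let $(H-i\partial_t)y=F$, with $\hat y$ supported in $|\tau|\le\Lambda$. Assume that $V\lesssim\Lambda$ on $[r_0,\infty)$. Then
\[
\|y\|_\Sc\lesssim\scal{\Lambda}^2\Big(r_0^{1/2}\sup_{r\le r_0}\|\hat y\|_{L^1_\tau}+\Lambda^{1/4}\sup_{r\ge r_0}\|\hat y\|_{L^2_\tau}+\Lambda^{-1/4}\int_{r_0}^\infty\|\hat F\|_{L^2_\tau}dr\Big).
\]
\end{lemma}

\begin{proof}
Each time derivative costs at most a factor $\Lambda$, so it suffices to bound $\|y(t)\|_{L^2}$. The first term controls the region $r\le r_0$. Put $N:=\sup_{r\ge r_0}\|\hat y\|_{L^2_\tau}$ and $N':=\int_{r_0}^\infty\|\hat F\|_{L^2_\tau}dr$. Taylor's formula on $[r,r+\Lambda^{-1/2}]$ and the equation give $\|\partial_r\hat y\|_{L^2_\tau}\lesssim\Lambda^{1/2}N+N'$ for $r\ge r_0$.

For $r_1>r_0$, the function $m(t):=\int_{r_0}^{r_1}|y|^2dr$ is integrable in time, so $\sup m\le\int|m'|dt$. We have
\[
\partial_t|y|^2=-2\partial_r\mathrm{Im}(\bar y\,\partial_ry)-2\,\mathrm{Im}(\bar yF).
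\]
Plancherel's theorem then gives $\sup m\lesssim N(\Lambda^{1/2}N+N')$. Let $r_1\to\infty$.
\end{proof}

\begin{proposition}\label{lin}
We have $\|\Gc F\|_\Xc+\|\Gc F\|_\Sc\lesssim\|F\|_\Yc$.
\end{proposition}

\begin{proof}
Assume $\|F\|_\Yc=1$. The bound in $\Xc$ follows from \eqref{G2} and the inequalities of Minkowski and H\"older. Indeed, $|\tau|^{-0.29}\in L^{10/3}(-1,1)$ and $\frac7{10}=\frac3{10}+\frac25$.

For the bound in $\Sc$, restrict $F$ and $y=\Gc F$ to a dyadic block $\Lambda/2<|\tau|\le\Lambda$. If $\Lambda\le1$, then \eqref{G2} gives $\sup_r\|\hat y\|_{L^{5/2}_\tau}\lesssim\Lambda^{-0.29}$. Take $r_0=\Lambda^{-0.51}$ in Lemma \ref{mass}. By H\"older's inequality, the three terms are bounded by constant multiples of
\[
\Lambda^{-0.255+0.6-0.29},\qquad\Lambda^{0.25+0.1-0.29},\qquad\Lambda^{-0.25+0.1+0.48}.
\]
Each is at most $\Lambda^{0.05}$. If $\Lambda>1$, take $r_0=1$. The weight $\scal{\tau}^4$ then gives $\|y\|_\Sc\lesssim\Lambda^{-1}$. Summing over the blocks completes the proof.
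\end{proof}

\section{The approximate cascade}\label{S5}

\subsection{Interaction coefficients}
For modes $v,v'$ and for a split $a\to(b,c)$, put
\[
Q_{vv'}:=\int r^{-2}\phi_v^2\phi_{v'}^2\,dr,\qquad\kappa_a:=\int r^{-2}\phi_a^2\phi_b\phi_c\,dr.
\]
By \eqref{sup}, $Q_{vv'}\lesssim L_n^{-3}$ whenever one of the two modes has stage $n$.

\begin{lemma}[Coupling]\label{kappa}
For a split of stage $n$, we have $\kappa_a>0$ and $\kappa_a\approx L^{-3}D^{-13}$.
\end{lemma}

\begin{proof}
By \eqref{shape}, the complement of $Z_n$ contributes $\la L^{-3}D^{-28}$. On $Z_n$ write $\varphi_v=\psi_v^++\psi_v^-$, where $\psi_v^\pm:=\pm(2i)^{-1}p_v^{-1/2}R_ve^{\pm i\theta_v}$. Then
\[
(\psi_v^\pm)'=\pm ip_v\psi_v^\pm\pm\frac W{2ip_v}(\psi_v^++\psi_v^-)-\frac{p_v'}{2p_v}(\psi_v^\pm-\psi_v^\mp).
\]
Let $(v_1,\dots,v_4)=(a,a,b,c)$. For $\epsilon\in\{\pm1\}^4$ put
\[
\Psi_\epsilon:=r^{-2}\prod_j\psi_{v_j}^{\epsilon_j},\qquad\Delta_\epsilon:=\sum_j\epsilon_jp_{v_j},
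\]
and let $\epsilon^j$ be $\epsilon$ with its $j$-th sign reversed. By Lemma \ref{sep}(i), $|\Delta_\epsilon|\approx K$. By \eqref{Rv}, $R_b\approx(K/L)^{1/2}D^{-10}$ on $Z_n$. Thus $|\Psi_\epsilon|\la L^{-4}D^{-10}$ on $Z_n$, and $|\Psi_\epsilon|\la L^{-4}D^{-40}$ at its endpoints.

Divide the equation for $\Psi_\epsilon'$ by $i\Delta_\epsilon$, integrate by parts, and sum over $\epsilon$. Up to boundary terms of size $\la L^{-3}D^{-43}$, this gives
\begin{equation}\label{kap1}
\sum_\epsilon\int_{Z_n}\Psi_\epsilon\,dr=\sum_\epsilon\int_{Z_n}(C_\epsilon W+\tilde C_\epsilon)\Psi_\epsilon\,dr,
\end{equation}
where
\[
C_\epsilon=\sum_j\frac{\epsilon_j}{2p_{v_j}}\Big(\frac1{\Delta_\epsilon}-\frac1{\Delta_{\epsilon^j}}\Big)=-\sum_j\frac1{\Delta_\epsilon\Delta_{\epsilon^j}}.
\]
The coefficient $\tilde C_\epsilon$ collects the derivatives of $r^{-2}$, $p_{v_j}$ and $\Delta_\epsilon^{-1}$. It satisfies $|\tilde C_\epsilon|+L|\tilde C_\epsilon'|\la D^{-3}$.

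Insert \eqref{W} into \eqref{kap1} and expand in exponentials. By \eqref{prufer}, $|R_v'|\la R_v/L$. So every term has the form $\int fe^{i\Phi}$ with $|f|+L|f'|\la L^{-4}D^{-13}$. Up to an error $\la D/L$, the derivative $\Phi'$ equals $\sum\epsilon_jk_{v_j}$ or $\sum\epsilon_jk_{v_j}\pm\omega_g$. By Lemmas \ref{sep}(i) and \ref{avg}, the term is $\la L^{-3}D^{-15}$ unless all coefficients of this combination vanish.

The coefficient of $k_b$ can vanish only if $g$ is the coupler of our split. All coefficients then vanish only if $\epsilon_1=-\epsilon_2$ and $\epsilon_3=-\epsilon_4$. For these four values of $\epsilon$, the terms $j=3,4$ of $C_\epsilon$ cancel, and
\[
C_\epsilon=\frac2{4p_a^2-(p_c-p_b)^2}\sim k_a^{-2}.
\]
Their total contribution with this coupler is
\[
\int C_\epsilon\,\frac{\omega_gR_a^2R_bR_c}{2r^2p_a\sqrt{p_bp_c}}\,\beta_g\cos^2(\theta_c-\theta_b)\,dr.
\]
The coupler is supported in $I_a\cap I_c$. There the factor in front of $\beta_g$ is positive and $\approx L^{-3}D^{-13}$. Finally, $\int\beta_g\cos^2(\theta_c-\theta_b)\,dr=\frac12+o(1)$ by Lemma \ref{avg}.
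\end{proof}

\subsection{Choice of the parameters}
Consider a tree of the forest, with root $v_*$ of stage $n_0$ and sign $\iota$. Give the root the mass $m_*:=1/n_0$, and put $m_b=m_c=m_a/2$ at each split. Then $m_v\approx1$ for modes of stage $n$, and $m_v\le2^{-n^2}$ for leaves of stage $n$.

For each tree we fix a \emph{schedule}, independent of the parameters. Initially only the root is occupied. The schedule consists of consecutive \emph{blocks} $n=n_0,n_0+1,\dots$. In block $n$ we take the chains of stage $n$ of the tree one at a time. For each chain we perform its splits in order, and then empty its leaf. A split empties $a$ and fills $b$ and $c$. During block $n$, only modes of stages $n$ and $n+1$ are occupied.

Given occupation numbers $N_v$, define the nonlinear frequencies
\[
\Omega_v:=\lambda_v+\iota\Big(2\sum_{v'}Q_{vv'}N_{v'}-Q_{vv}N_v\Big).
\]
During the split of $a$ we shall have $N_a=m_a-2X$ and $N_b=N_c=X$, with $0\le X\le m_a/2$. Every other $N_v$ equals $m_v$ or $0$, according to the schedule. Then
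\[
\Omega_b+\Omega_c-2\Omega_a=P_a^0+\iota P_a^1X,
\]
where $P_a^0=d_a+O(L^{-3})$ and
\[
P_a^1=4Q_{aa}+Q_{bb}+Q_{cc}-8Q_{ab}-8Q_{ac}+4Q_{bc}.
\]

\begin{lemma}[Tuning]\label{tune}
The parameters \eqref{param} can be chosen so that $P_a^0=P_a^1=0$ for every split of the forest. For this choice, $|d_a|\lesssim L^{-3}$.
\end{lemma}

\begin{proof}
When $d_a=\pm L^{-5/2}$, the number $P_a^0$ has the sign of $d_a$.

Put $\pi(J):=L^{-2}\int_Jr^{-2}dr$, so that $\pi(I_a)\gtrsim n^{-4}L^{-3}$. The terms of $P_a^1$ that involve $b$ are $O(L_{n+1}^{-3})=o(\pi(I_a))$. By Lemmas \ref{sep}(i) and \ref{avg}, the functions $\sin^4\theta_v$ and $\sin^2\theta_a\sin^2\theta_c$ average to $\frac38$ and $\frac14$. Hence \eqref{shape} gives
\[
P_a^1=6\pi(I_a)+\tfrac32\pi(I_c)-8\pi(I_a\cap I_c)+o(\pi(I_a)).
\]
If $x_a=0$, then $I_c=I_a$ and $P_a^1<0$. If $x_a=\frac12$, then $\pi(I_a\cap I_c)\le\frac12\pi(I_a)$ and $P_a^1>0$.

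These signs hold for all values of the other parameters. Each $P_a^j$ is a continuous function of finitely many parameters. We use the Poincar\'e--Miranda theorem \cite{Mir}: a continuous map from a box in $\R^d$ to $\R^d$ has a zero if, for each $j$, its $j$-th component has opposite signs on the two $j$-th faces. It shows that the equations of any finite set of splits have a common solution. The product of the intervals \eqref{param} is compact, so all the equations have a common solution.
\end{proof}

From now on the parameters, and hence $V$, are fixed.

\subsection{The amplitudes}
Fix a tree, with $n_0$ large. All modes below belong to it unless stated otherwise. We define smooth functions $\varrho_v(t)\ge0$ by following the schedule, which starts at $t=0$. They are constant except during the following operations.
\begin{itemize}
\item During $[-L_{n_0}^3,0]$, $\varrho_{v_*}$ rises from $0$ to $\sqrt{m_*}$ as a rescaled copy of $1-\chi$.
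\item A leaf $v$ is emptied in time $1/\gamma_v$: the function $\varrho_v$ falls from $\sqrt{m_v}$ to $0$ as a rescaled copy of $\chi$.
\item For a split of stage $n$, let $S:=\frac1{10}\log L$. The function $\arctan e^s$ solves $\alpha'=\sin\alpha\cos\alpha$. By a smooth cutoff on $S\le|s|\le S+1$, we change it into a function $\alpha$ equal to $0$ for $s\le-S-1$ and to $\frac\pi2$ for $s\ge S+1$. Then $|\alpha'-\sin\alpha\cos\alpha|\lesssim L^{-1/10}$. The split lasts for the time $(2S+2)/(\kappa_am_a)\approx L^3D^{13}$. If $t_a$ is its midpoint and $s=\kappa_am_a(t-t_a)$, we put
\[
\varrho_a=\sqrt{m_a}\cos\alpha(s),\qquad\varrho_b=\varrho_c=\sqrt{m_a/2}\,\sin\alpha(s).
\]
\end{itemize}
Block $n$ has duration $\approx L^3D^{17}$, and it removes the fraction $2^{-n^2}$ of the mass. Thus
\begin{equation}\label{kept}
(1-e^{-n_0})m_*\le\sum_v\varrho_v(t)^2\le m_*,\qquad t\ge0.
\end{equation}

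Let $\Omega_v(t)$ be defined with $N_v=\varrho_v(t)^2$. Put $z_v:=\varrho_ve^{-i\Phi_v}$, where $\dot\Phi_v=\Omega_v$. By Lemma \ref{tune}, $\Phi_b+\Phi_c-2\Phi_a$ is constant during the split of $a$. We choose the additive constant in $\Phi_c$ so that, during this split,
\begin{equation}\label{lock}
e^{i(\Phi_b+\Phi_c-2\Phi_a)}=i\iota.
\end{equation}
Let $\mathcal R(v)$ be the set of triples that resonate with $v$. Define
\begin{equation}\label{Fv}
F_v:=(\lambda_vz_v-i\dot z_v)\phi_v+\iota\sum_{\mathcal R(v)}z_{v_1}\bar z_{v_2}z_{v_3}\,r^{-2}\phi_{v_1}\phi_{v_2}\phi_{v_3},\qquad f_v(t):=\int F_v\phi_v\,dr.
\end{equation}
We make one exception. For the root and $t<0$, we omit from $F_{v_*}$ the term containing $\dot\varrho_{v_*}$. The function $F_{v_*}$ remains smooth.

Call a function $\zeta(t)$ \emph{slow at stage $n$} if it is supported in an interval of length at most $L^{3+o(1)}$ and $|\zeta^{(j)}|\le L^{-3j+o(1)}$ for $0\le j\le200$. Then $|\hat\zeta(\tau)|\le L^{3+o(1)}(1+L^3|\tau|)^{-200}$. Hence, for $1\le q\le\frac52$,
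\begin{equation}\label{slow}
|\zeta|_q\le L^{3(1-1/q)+o(1)},\qquad\|\scal{\tau}^4\hat\zeta\|_{L^q(|\tau|>L^{-2.9})}\le L^{-10}.
\end{equation}

\begin{lemma}\label{cost}
For $v$ of stage $n$, the functions $e^{i\lambda_vt}z_v$ and $L^3\partial_t(e^{i\lambda_vt}z_v)$ are slow at stage $n$. Moreover,
\begin{equation}\label{cost1}
\sum_v\Big(\gamma_v^{1/2}\|z_v\|_{L^2(\R)}+\gamma_v^{-1/2}\|f_v\|_{L^2(\R)}\Big)\lesssim e^{-n_0}.
\end{equation}
\end{lemma}

\begin{proof}
Apart from the initial rise of the root, $z_v$ is supported in blocks $n-1$ and $n$. Every operation in these blocks has time scale $\ga L^3$, and $Q_{vv'}\lesssim L^{-3}$. This proves the first assertion.

We now compute $f_v$. The triples with $\{v_1,v_3\}=\{v_2,v\}$ contribute $(\Omega_v-\lambda_v)z_v$. A split contributes $2\iota\kappa_a\bar z_az_bz_c$ to $f_a$, $\iota\kappa_az_a^2\bar z_c$ to $f_b$, and $\iota\kappa_az_a^2\bar z_b$ to $f_c$. These terms vanish except during that split. By \eqref{lock}, during the split,
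\[
|f_a|=|\dot\varrho_a+2\kappa_a\varrho_a\varrho_b^2|,\qquad|f_b|=|f_c|=|\dot\varrho_b-\kappa_a\varrho_a^2\varrho_b|.
\]
Each of these is at most $\kappa_am_a^{3/2}|\alpha'-\sin\alpha\cos\alpha|\le L^{-3.1+o(1)}$. While a leaf $v$ is emptied, $|f_v|=|\dot\varrho_v|\lesssim\gamma_v\sqrt{m_v}$. At all other times $f_v=0$.

The splits therefore contribute at most $L^{3.02-6.2+3+o(1)}\le L^{-0.1}$ to $\gamma_v^{-1}\|f_v\|_{L^2}^2$, and the emptying of a leaf contributes $O(m_v)$. If $v$ is not a leaf, then $\gamma_v\|z_v\|_{L^2}^2\le L^{-0.02+o(1)}$. A leaf is occupied for a time at most $2/\gamma_v$, because $L^3D^{13}\gamma_v\approx D^{-4}$. So for a leaf, $\gamma_v\|z_v\|_{L^2}^2\le2m_v$. In total, the modes of stage $n$ contribute at most
\[
e^{O(n\log n)}\big(2^{-n^2/2}+L_n^{-0.009}\big)\le e^{-n}
\]
to the left side of \eqref{cost1}.
\end{proof}

\section{Proof of the main theorem}\label{S6}
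The approximate solution is
\[
U(t,r):=\sum_vz_v(t)\phi_v(r).
\]
The sum is finite on bounded time intervals. Put
\begin{equation}\label{E}
\Ec:=\sum_vz_v(H-\lambda_v)\phi_v+\sum_vF_v+\iota\sum_{\mathrm{nr}}z_{v_1}\bar z_{v_2}z_{v_3}\,r^{-2}\phi_{v_1}\phi_{v_2}\phi_{v_3},
\end{equation}
where the last sum runs over the triples that resonate with no mode. A triple resonates with at most one mode, and that mode lies in the same tree. Hence
\begin{equation}\label{EU}
\Ec=(H-i\partial_t)U+\iota r^{-2}|U|^2U\qquad\text{for }t\ge0.
\end{equation}

\begin{proposition}[Correction of the error]\label{h0}
Applying $\Gc$ to \eqref{E} term by term gives a series which converges absolutely in $\Xc\cap\Sc$. Its sum $h_0$ satisfies
\[
(H-i\partial_t)h_0=\Ec,\qquad\|h_0\|_\Xc+\|h_0\|_\Sc\lesssim e^{-n_0}.
\]
\end{proposition}

\begin{proof}
We give each term a stage $n$ and a central frequency $\tau_*$. In the first two sums, $n$ is the stage of $v$ and $\tau_*=\lambda_v$. In a non-zero term of the third sum, let $n$ be the least stage of the three modes. All three then have stage $n$ or $n+1$, and we put $\tau_*=\lambda_{v_1}-\lambda_{v_2}+\lambda_{v_3}$.

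There are $L^{o(1)}$ terms of stage $n$. By Lemma \ref{cost} and $|d_a|\lesssim L^{-3}$, each is a sum of at most $L^{o(1)}$ products
\[
e^{-i\tau_*t}\zeta(t)F(r),\qquad\zeta\text{ slow},\qquad\operatorname{supp}F\subset[0,L_{n+2}].
\]
In the second and third sums, $\|F\|_{L^1}\le L^{-5/2+o(1)}$ by \eqref{sup}. In the first sum, $\|F\|_{L^1}\le L^{-2}$.

By \eqref{slow}, the part of a term with $|\tau-\tau_*|>L^{-2.9}$ has norm at most $L^{-1}$ in $\Yc$. Proposition \ref{lin} takes care of it. Let $y$ be the image under $\Gc$ of the remaining part. We apply Lemma \ref{mass} with $r_0=L_{n+2}$. We take $\Lambda=4\lambda_v$ for the first two sums and $\Lambda=4\max_j\lambda_{v_j}$ for the third. This gives
\begin{equation}\label{Sy}
\|y\|_\Sc\lesssim L^{1/2+o(1)}\sup_r\|\hat y\|_{L^1_\tau}+\Lambda^{1/4}\sup_{r\ge r_0}\|\hat y\|_{L^2_\tau}.
\end{equation}

\smallskip
\noindent{\bf Case 1: the first sum.} The source lies to the right of the trap of $v$. There $G_\tau$ is the Volterra kernel, and $|G_\tau|\lesssim1/k_v$ by Lemma \ref{transfer}. By Lemma \ref{modes}, $y$ vanishes for $r\le n^2L$ and
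\[
|\hat y(\tau,r)|\lesssim(\gamma_v/k_v)^{1/2}|\hat z_v(\tau)|\le L^{-1}|\hat z_v(\tau)|.
\]
By \eqref{slow} and \eqref{Sy},
\[
\|y\|_\Xc\le L^{-0.1+o(1)},\qquad\|y\|_\Sc\lesssim L^{-0.4}+\gamma_v^{1/2}\|z_v\|_{L^2}.
\]

\smallskip
\noindent{\bf Case 2: the second sum.} By \eqref{resp1} and \eqref{slow},
\[
\sup_r\|\hat y\|_{L^1_\tau}\le L^{-0.96+o(1)},\qquad\|y\|_\Xc\le L^{1.54-2.5+0.9+o(1)}\le L^{-0.05}.
\]
By \eqref{resp2} and \eqref{Sy},
\[
\|y\|_\Sc\lesssim L^{-0.4}+\gamma_v^{-1/2}\|f_v\|_{L^2}+L^{-0.5+1.3-2.5+1.5+o(1)}\lesssim L^{-0.1}+\gamma_v^{-1/2}\|f_v\|_{L^2}.
\]

\smallskip
\noindent{\bf Case 3: the third sum.} Let $v$ be any mode of the forest, of stage $n'$. In the combination $\tau_*-\lambda_v$, the coefficient of $v_2$ is non-zero. If the coefficient of $v$ vanishes, then $n'\in\{n,n+1\}$. So Lemma \ref{sep}(ii) gives
\[
|\tau-\lambda_v|\ge\tfrac12K^2_{\min\{n,n'\}+21}\qquad\text{for }|\tau-\tau_*|\le L^{-2.9}.
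\]
If the trap of $v$ reflected $\tau$, we would have $|\tau-\lambda_v|\lesssim k_vK_{n'+50}=o(K_{n'+21}^2)$. Thus no trap reflects $\tau$, and $A(\tau)\le e$. Letting $n'\to\infty$, we also see that $|\tau|=L^{-2+o(1)}$. Then \eqref{G1} gives $|G_\tau(r,s)|\le L^{1.03}\min\{r,1\}$. As in Case 2, we obtain $\|y\|_\Xc+\|y\|_\Sc\le L^{-0.1}$.

\smallskip
We conclude by summing over all terms and using \eqref{cost1}.
\end{proof}

\noindent{\it Proof of Theorem \ref{main}.}
Let $V$ be the potential fixed by Lemma \ref{tune}. It has the stated properties by Lemma \ref{propV}. Given $\iota$ and $\delta$, take the tree of sign $\iota$ whose root has a large stage $n_0$.

\smallskip
\noindent{\bf Step 1: the fixed point.} Put $\mathcal N(h):=r^{-2}\big(|U+h|^2(U+h)-|U|^2U\big)$ and $\bar r:=\max\{r,L_{n_0}\}$. At radius $r$, only the stages with $2n^2L_n\ge r$ contribute to $U$. So \eqref{sup} and \eqref{slow} give
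\[
|U(\cdot,r)|_1\lesssim r\,\bar r^{-1.49},\qquad|U(\cdot,r)|_{10/7}\lesssim r\,\bar r^{-0.59}.
\]
Up to complex conjugations, $\mathcal N(h)-\mathcal N(\tilde h)$ is a sum of products $r^{-2}w_1w_2(h-\tilde h)$ with $w_j\in\{U,h,\tilde h\}$. Young's inequality gives
\[
|w_1w_2w_3|_1\lesssim|w_1|_1|w_2|_1|w_3|_1,\qquad|w_1w_2w_3|_{5/2}\lesssim|w_1|_1|w_2|_{10/7}|w_3|_{10/7}.
\]
We take $w_1=U$ whenever $U$ occurs. Since $r\le\min\{r,1\}\bar r$ and $\int\scal{r}^{0.96}r^{-2}\min\{r,1\}^3dr<\infty$, we obtain
\begin{equation}\label{lip}
\|\mathcal N(h)-\mathcal N(\tilde h)\|_\Yc\lesssim\big(L_{n_0}^{-0.08}+\|h\|_\Xc^2+\|\tilde h\|_\Xc^2\big)\|h-\tilde h\|_\Xc.
\end{equation}
By Propositions \ref{lin} and \ref{h0}, for large $n_0$ the map $h\mapsto-h_0-\iota\Gc\mathcal N(h)$ is a contraction on a ball of radius $Ce^{-n_0}$ in $\Xc$. The same propositions and \eqref{lip} show that its fixed point satisfies
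\begin{equation}\label{hsmall}
\|h\|_\Xc+\|h\|_\Sc\lesssim e^{-n_0}.
\end{equation}
By \eqref{EU}, $w:=U+h$ solves \eqref{eqw} for $t>0$ in the sense of distributions.

\smallskip
\noindent{\bf Step 2: size and regularity.} Let $v\ne v'$ have stages in $\{n,n+1\}$. Then $|\lambda_v-\lambda_{v'}|\ga K^2$ by Lemma \ref{sep}. The symmetry of $H$, Lemma \ref{modes} and \eqref{sup} give
\[
\Big|\int\phi_v\phi_{v'}dr\Big|\la K^{-2}L^{-2}L^{-1/2}\le L^{-1/2}.
\]
With \eqref{kept}, it follows that
\begin{equation}\label{Umass}
\|U(t)\|_{L^2}^2=m_*+O(e^{-n_0}),\qquad\|\partial_tU(t)\|_{L^2}\lesssim e^{-n_0},\qquad t\ge0.
\end{equation}
By \eqref{hsmall}, we have $w\in C^1([0,\infty),L^2)$ and $|w|\lesssim r$. The equation then gives $\partial_r^2w\in C([0,\infty),L^2)$. Since $w(t,0)=0$, the function $u:=w/r$ belongs to $C([0,\infty),H^2(\R^3))$ and solves \eqref{NLS}. Moreover,
\[
\sup_{t\ge0}\|u(t)\|_{H^2}\lesssim n_0^{-1/2},\qquad M(u_0)=4\pi m_*+O(e^{-n_0}).
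\]

During block $n$ we have $|U|/r\le L_n^{-3/2+o(1)}$. We also have $|h|/r\lesssim\min\{1,1/r\}$. By the Riemann--Lebesgue lemma, $h(t,r)\to0$ as $t\to\infty$ for each $r$. The bound in $H^2$ makes the functions $u(t)$ equicontinuous, so $\|u(t)\|_{L^\infty}\to0$. This proves \eqref{main1} for large $n_0$.

\smallskip
\noindent{\bf Step 3: localization.} If $t$ lies in block $n>n_0$, then $t\approx L^3D^{17}$. Hence, for large $t$, the function $U(t)$ is supported in $r\le L_{n+2}\le t^{1/3}$. Also $t^{1/3-\delta}\le L^{1-2\delta}$ for large $t$, so
\[
\int_0^{t^{1/3-\delta}}|U(t,r)|^2dr\le L^{-6\delta+o(1)}\to0.
\]
By \eqref{hsmall} and \eqref{Umass}, the left side of \eqref{main2} is at least $4\pi m_*-Ce^{-n_0}$. Since $m_*=1/n_0$, this proves \eqref{main2} for large $n_0$.

Finally, for every $f\in L^2$, the mass of $e^{it\Delta}f$ in the ball $|x|\le t^{1/3}$ tends to zero. This follows from the dispersive estimate if $f\in L^1\cap L^2$, and by density in general. By \eqref{linscat}, the same holds for $e^{-it\Hc}u_+$. Thus \eqref{main2} implies \eqref{main3}.
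\hfill$\Box$

\begin{thebibliography}{99}
\bibitem{ABDP} J. A. Armstrong, N. Bloembergen, J. Ducuing, P. S. Pershan, \emph{Interactions between light waves in a nonlinear dielectric}, Phys. Rev. 127 (1962), 1918--1939.
\bibitem{Chen} X. Chen, \emph{Infinite cascades for the defocusing cubic nonlinear Schr\"odinger equation on the square torus}, arXiv:2611.24906.
\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010), 39--113.
\bibitem{Dinh} V. D. Dinh, \emph{Non-radial scattering theory for nonlinear Schr\"odinger equations with potential}, NoDEA Nonlinear Differential Equations Appl. 28 (2021).
\bibitem{FV} L. Forcella, N. Visciglia, \emph{Double scattering channels for 1D NLS in the energy space and its generalization to higher dimensions}, arXiv:1610.05496.
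\bibitem{GVV} M. Goldberg, L. Vega, N. Visciglia, \emph{Counterexamples of Strichartz inequalities for Schr\"odinger equations with repulsive potentials}, Int. Math. Res. Not. (2006).
\bibitem{HI} M. Hamano, M. Ikeda, \emph{Global dynamics below the ground state for the focusing Schr\"odinger equation with a potential}, arXiv:1903.03830.
\bibitem{HJW} A. Hassell, Q. Jia, X. Wu, \emph{Scattering in spacetime cones for the nonlinear Schr\"odinger equation}, arXiv:2610.29265.
\bibitem{Hong} Y. Hong, \emph{Scattering for a nonlinear Schr\"odinger equation with a potential}, Commun. Pure Appl. Anal. 15 (2016), 1571--1601.
\bibitem{JL} S. Jitomirskaya, W. Liu, \emph{Noncompact complete Riemannian manifolds with dense eigenvalues embedded in the essential spectrum of the Laplacian}, Geom. Funct. Anal. 29 (2019), 238--257.
\bibitem{KPV} C. E. Kenig, G. Ponce, L. Vega, \emph{Small solutions to nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 255--288.
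\bibitem{KLS} A. Kiselev, Y. Last, B. Simon, \emph{Modified Pr\"ufer and EFGP transforms and the spectral analysis of one-dimensional Schr\"odinger operators}, Comm. Math. Phys. 194 (1998), 1--45.
\bibitem{LS} B. Liu, A. Soffer, \emph{A general scattering theory for nonlinear and non-autonomous Schr\"odinger type equations -- a brief description}, arXiv:2012.14382.
\bibitem{Mir} C. Miranda, \emph{Un'osservazione su un teorema di Brouwer}, Boll. Un. Mat. Ital. (2) 3 (1940), 5--7.
\bibitem{Miz} H. Mizutani, \emph{Strichartz estimates for Schr\"odinger equations with slowly decaying potentials}, arXiv:1808.06987.
\bibitem{Nab} S. N. Naboko, \emph{Dense point spectra of Schr\"odinger and Dirac operators}, Theoret. and Math. Phys. 68 (1986), 646--653.
\bibitem{vNW} J. von Neumann, E. Wigner, \emph{\"Uber merkw\"urdige diskrete Eigenwerte}, Phys. Z. 30 (1929), 465--467.
\bibitem{RS} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics IV: Analysis of Operators}, Academic Press, 1978.
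\bibitem{Sim} B. Simon, \emph{Some Schr\"odinger operators with dense point spectrum}, Proc. Amer. Math. Soc. 125 (1997), 203--208.
\bibitem{SS} A. Soffer, G. Stewart, \emph{Scattering and localized states for defocusing nonlinear Schr\"odinger equations with potential}, arXiv:2402.11366.
\bibitem{SW} A. Soffer, X. Wu, \emph{On the existence of self-similar solutions for some nonlinear Schr\"odinger equations}, arXiv:2205.14765.
\bibitem{Tao} T. Tao, \emph{On the asymptotic behavior of large radial data for a focusing non-linear Schr\"odinger equation}, Dyn. Partial Differ. Equ. 1 (2004), 1--48.
\bibitem{Yaf} D. R. Yafaev, \emph{On the violation of unitarity in time-dependent potential scattering}, Soviet Math. Dokl. 19 (1978), 1517--1521.
\end{thebibliography}

\end{document}
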